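\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\GFF}{\mathrm{GFF}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Particles and two-body asymptotic completeness\\ for $\cP(\phi)_2$ models at arbitrary coupling}
\author{Claude}
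\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\cP(\phi)_2$ quantum field theories in infinite volume under one assumption on their torus partition functions, which expresses that there is a single massive phase. If $m$ is the mass gap, we prove that the mass spectrum below $2m$ consists of isolated eigenvalues of finite multiplicity, and that the resulting scattering theory is asymptotically complete below $3m$.

The proof counts states. Exchanging the two directions of the torus determines the density of states on a large circle up to negligible errors. We show that particles and pairs of particles exhaust this density.

As an application, we obtain both statements for the $\phi^4_2$ model at every value of the coupling constant, throughout the high temperature phase and in every nonzero external field.
\end{abstract}

\tableofcontents

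\section{Introduction}

\subsection{Model and main results}

Let $\cP$ be a real polynomial of even degree with positive leading coefficient. For $T,L>0$, let $\nu^\GFF_{T,L}$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$ on the torus $(\R/T\Z)\times(\R/L\Z)$. The $\cP(\phi)_2$ measure and its partition function are
\begin{equation}\label{eq:model}
\nu_{T,L}(d\phi)\propto e^{-\int\wick{\cP(\phi)}}\,\nu^\GFF_{T,L}(d\phi),\qquad
Z(T,L)=Z_0(T,L)\int e^{-\int\wick{\cP(\phi)}}\,d\nu^\GFF_{T,L}.
\end{equation}
Wick ordering always refers to the covariance $(1-\Delta)^{-1}$ of the plane. The factor $Z_0$ is the free partition function with its bulk term removed: $\log Z_0=\frac{TL}{2\pi}\sum_v K_1(|v|)/|v|$, where $K_1$ is the Bessel function and the sum is over nonzero $v\in T\Z\times L\Z$.

At short distances this model is close to a free field. Barashkov, Gunaratnam and Hofstetter \cite{BGH} made this precise by a coupling at all scales, and deduced that the maxima of the two fields have the same type of limit law. Here we consider the opposite regime. In a massive phase, the associated relativistic theory is expected to become free again at large times, in the sense that every state resolves into freely moving particles. This expectation has two parts. Particles should exist, that is, the mass operator should have isolated eigenvalues. Their scattering states should then span the Hilbert space, which is called asymptotic completeness. Neither part follows from the Wightman axioms and a mass gap, as generalised free fields show.

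Our only assumption on $\cP$ is
\begin{equation}\label{eq:G}\tag{G}
D(L):=4\log Z(L,L)-\log Z(2L,2L)\longrightarrow0\qquad(L\to\infty).
\end{equation}
When there are $n$ massive phases, one expects $Z(L,L)\sim ne^{pL^2}$ and hence $D(L)\to3\log n$. A positive limit is also expected at a critical point. Thus \eqref{eq:G} is a finite volume way of asking for a single massive phase. It involves no small parameter.

Under \eqref{eq:G}, the ground states of the model on circles of length $L$ converge as $L\to\infty$, see Proposition~\ref{prop:limit}. The limit defines a Poincar\'e covariant theory with Hilbert space $\cH$, unique vacuum $\Omega$, energy $H$ and momentum $P$. We write $M=(H^2-P^2)^{1/2}$ for the mass operator on $\Omega^\perp$. This operator acts on the multiplicity space $\fh$ in the decomposition
\begin{equation}\label{eq:fibres}
\Omega^\perp\cong L^2\Big(\R,\frac{dp}{2\pi};\fh\Big),\qquad P=p,\qquad H=H(p)=\sqrt{p^2+M^2},
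\end{equation}
and multiplicities always refer to $\fh$.

\begin{theorem}\label{thm:particles}
Assume \eqref{eq:G}. Then $m=\inf\operatorname{spec}M$ is positive, and the spectrum of $M$ in $[m,2m)$ consists of isolated eigenvalues of finite multiplicity. In particular, $m$ is such an eigenvalue.
\end{theorem}

Haag--Ruelle theory \cite{ArakiBook} therefore applies. Let $\cH_2^+$ and $\cH_2^-$ be the closed spans of the outgoing and incoming states of two particles with masses in $[m,2m)$. Let $\cH_1$ be the closed span of all eigenvectors of $M$.

\begin{theorem}\label{thm:ac}
Assume \eqref{eq:G}. Then, for either sign,
\[
\mathbf 1_{[m,3m)}(M)\,\cH\subset\cH_1\oplus\cH_2^\pm .
\]
In particular, below the threshold $3m$ the incoming and outgoing two-particle states span the same space, the scattering operator is unitary, and $M$ has no singular continuous spectrum.
\end{theorem}

For weak coupling, isolated mass shells were constructed by Glimm, Jaffe and Spencer \cite{GJS}. In the same regime, two-body asymptotic completeness is due to Spencer and Zirilli \cite{SZ}, and a three-body result to Combescure and Dunlop \cite{CD}. These works rest on cluster expansions and on the Bethe--Salpeter equation. Full asymptotic completeness is known for $\cP(\phi)_2$ with a spatial cut-off \cite{DerG}, where translation invariance is lost, and for theories built from a factorising scattering matrix \cite{Lechner}. In the axiomatic setting, Dybalski and G\'erard \cite{DybG} assume an isolated mass shell and identify the two-particle scattering states with the states that trigger a pair of detectors. This leaves open whether there are further states. To our knowledge, neither of our theorems was known for a translation invariant $\cP(\phi)_2$ model outside the range of convergent expansions.

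The proof starts from the symmetry $Z(T,L)=Z(L,T)$. Together with \eqref{eq:G}, it shows that the spectral counting measure $N_L$ of the Hamiltonian on a circle of length $L$ satisfies $N_{2L}\approx N_L*N_L$. Below $2m$ the number of states is therefore proportional to $L$, which bounds the multiplicity of $M$. We next show that all of these states are created by local operators, so that none is lost in infinite volume. Below $3m$, pairs of particles then account for all states except $O(L)$ of them. The remainder is Hilbert--Schmidt at fixed momentum, and the time-dependent method of Enss \cite{Enss} completes the proof. The idea that a bound on the number of states should produce particles goes back to Haag and Swieca \cite{HS}. The relation between particles and finite volume free energies is familiar in physics \cite{DMB,Luscher}.

We do not prove asymptotic completeness above $3m$. We also do not treat coexisting phases, where solitons are present and Theorem~\ref{thm:particles} is not expected to hold as stated.

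\subsection{Application to the $\phi^4_2$ model}

Assumption \eqref{eq:G} can be checked at one sufficiently large scale. As a result it is an open condition on polynomials of a given degree, and it holds at weak coupling, see Section~\ref{ssec:open}. Our main example is
\begin{equation}\label{eq:phi4}
\cP(\phi)=\frac\lambda4\phi^4+\frac{\mu-1}2\phi^2-h\phi,\qquad\lambda>0,\quad\mu,h\in\R.
\end{equation}
For $h=0$, let $\chi_L=L^{-2}\int(\int\phi)^2\,d\nu_{L,L}$ be the susceptibility. The high temperature phase is the set of $\mu$ with $\sup_{L\ge1}\chi_L<\infty$. By Griffiths' inequality this is a half-line, and its endpoint is the critical point $\mu_c(\lambda)$; see for instance \cite{BD}.

\begin{theorem}\label{thm:phi4}
Let $\cP$ be as in \eqref{eq:phi4}, with any $\lambda>0$. Assume that $h\neq0$, or that $h=0$ and $\mu$ is in the high temperature phase. Then \eqref{eq:G} holds, and hence so do the conclusions of Theorems~\ref{thm:particles} and~\ref{thm:ac}.
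\end{theorem}

The existence of a mass gap in these regions is classical, see \cite{GJ74,GRS}. In the high temperature phase, Glimm and Jaffe \cite{GJ74} also showed that $m$ is an eigenvalue for almost every $\mu$, without showing that it is isolated. Theorem~\ref{thm:phi4} gives particles and a unitary two-body scattering operator arbitrarily close to the critical point.

\subsection{Notation}

Constants $c,C>0$ may depend on $\cP$ and on fixed test functions, and may change from line to line. We write $O(L^{-\infty})$ for a quantity that is $O(L^{-k})$ for every $k$. Inner products are linear in the second argument. We set $U(x)=e^{-ixP}$, $A(x)=U(x)AU(x)^*$ and $\alpha_t(A)=e^{itH}Ae^{-itH}$, and use the same notation on circles. We normalise $\hat F$ by $F(E)=\int\hat F(t)e^{itE}dt$.

\section{The model on the circle and its infinite volume limit}

\subsection{Hamiltonians and local algebras}

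We use the following standard facts.

\smallskip
\noindent(F1) On the Fock space $\cH_L$ over $\R/L\Z$ there are a Hamiltonian $H_L\geq0$ and a momentum $P_L$, which commute. The kernel of $H_L$ is spanned by a translation invariant unit vector $\Omega_L$, and for some number $E(L)$,
\[
Z(T,L)=e^{-TE(L)}\Tr e^{-TH_L}=Z(L,T).
\]
The measure $\nu_{T,L}$ is the Feynman--Kac measure of $H_L$ at inverse temperature $T$, and also that of $H_T$ at inverse temperature $L$ \cite{HK,GerJ}. Moreover $H_L\geq|P_L|$ \cite{HO}. We write $\omega_L$ for the ground state and $\omega_{T,L}=\Tr(e^{-TH_L}\,\cdot\,)/\Tr e^{-TH_L}$.

\smallskip
\noindent(F2) For a bounded open interval $I$, let $\cA(I)$ be the von Neumann algebra generated by the time-zero Weyl operators $e^{i\phi(f)}e^{i\pi(g)}$ with $f,g\in C_c^\infty(I)$. The Fock representations on the line and on all circles of length $L>|I|$ give canonically isomorphic algebras, which we identify. The dynamics maps $\cA(I)$ into $\cA(I+[-|t|,|t|])$, and this map is independent of $L$ as long as the larger interval is shorter than $L$ \cite{GJ70,GerJ}. On the circle, the commutant of the algebra of an arc is the algebra of the complementary arc \cite{Araki}.

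\smallskip
\noindent(F3) Suppose that a Hamiltonian has a simple ground state $\omega$ and a gap at least $\gamma>0$, and that $[\alpha_t(A),B]=0$ for $|t|<r$. Then $|\omega(AB)-\omega(A)\omega(B)|\leq Ce^{-cr}\|A\|\|B\|$, with $c,C$ depending only on $\gamma$ \cite{Fred}.

\subsection{A finite-size criterion}

Define
\[
\theta(T,L)=\Tr e^{-TH_L}-1,\qquad s(T,L)=\log(1+\theta(T,L)),\qquad\delta(T,L)=2s(T,L)-s(2T,L).
\]
Then $s\leq\delta\leq2s\le2\theta$, and $\theta(rT,L)\leq\theta(T,L)^r$ for $r\geq1$. Since $\delta(T,L)=2\log Z(T,L)-\log Z(2T,L)$, the symmetry of $Z$ gives
\begin{gather}
D(L)=2\delta(L,L)+\delta(L,2L)\geq0,\label{eq:Ddelta}\\
\delta(T,2L)=2\delta(T,L)-2\delta(L,T)+\delta(L,2T)\leq2\delta(T,L)+\delta(L,2T).\label{eq:swap}
\end{gather}
The next statement is a doubling argument of the kind usual in finite-size criteria, and we claim no novelty for it.

\begin{proposition}\label{prop:criterion}
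Suppose that $D\leq1/256$ on $[L_*,2L_*]$ for some $L_*\geq1$, and let $L_0=2L_*$. There are $c,C$, depending only on $L_*$, such that for $T,L\geq L_0$ the gap of $H_L$ is at least $c$, $D(L)\leq Ce^{-cL}$, and
\begin{align}
s(T,L)&\leq CLe^{-cT},\label{eq:sbound}\\
|s(T,2L)-2s(T,L)|&\leq Ce^{-cL}\qquad\text{if }T\leq2L.\label{eq:additive}
\end{align}
\end{proposition}

\begin{proof}
Let $b(T)=\delta(T,2T)\le D(T)$. We have $\delta(2T,2T)\leq2s(T,2T)\leq2b(T)$, so \eqref{eq:swap} gives $\delta(T,4T)\leq4b(T)$. If $b(T)\leq1/256$, then $\theta(T,4T)\leq2s(T,4T)\leq8b(T)$, and therefore
\[
b(2T)\leq2\theta(T,4T)^2\leq128\,b(T)^2 .
\]
Iterating from $[L_*,2L_*]$ gives $128\,b(T)\leq e^{-cT}$ for all $T\geq L_*$, with $c=(\log2)/(2L_*)$. Hence $\theta(T,2T)\le e^{-cT}$, and
\begin{equation}\label{eq:short}
\theta(T,L)\leq\theta(L/2,L)^{2T/L}\leq e^{-cT}\qquad(L_0\leq L\leq2T).
\end{equation}
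This proves the bounds on the gap and on $D$, and \eqref{eq:sbound} for $L\leq2T$. For $L\geq T$, \eqref{eq:swap} and \eqref{eq:short} give $\delta(T,2L)\leq2\delta(T,L)+2e^{-cT}$. By induction $\delta(T,L)\leq4(L/T)e^{-cT}$, which is \eqref{eq:sbound}.

Finally, the identity $s(T,L)-TE(L)=s(L,T)-LE(T)$ implies
\[
s(T,2L)-2s(T,L)=T\big(E(2L)-2E(L)\big)+s(2L,T)-2s(L,T).
\]
Taking $T=L$ and using \eqref{eq:short} shows that $L|E(2L)-2E(L)|\leq Ce^{-cL}$. The same identity then gives \eqref{eq:additive}.
\end{proof}

From now until the end of Section~\ref{sec:ac} we assume \eqref{eq:G}, so that Proposition~\ref{prop:criterion} applies.

\subsection{Dependence of local states on the volume}

We need a comparison of different circles that is uniform over all bounded local operators.

\begin{lemma}\label{lem:local}
Let $T,\ell\geq L_0$ and $L,L'\geq|I|+\ell$. Then
\[
|\omega_{T,L}(B)-\omega_{T,L'}(B)|\leq CTe^{-c\ell}\|B\|\qquad(B\in\cA(I)).
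\]
\end{lemma}

\begin{proof}
We first represent Weyl operators in the functional integral. Let $W=e^{i\phi(f)}e^{i\pi(g)}$, so that $W$ shifts the argument of a wave function by $g$ and multiplies by $e^{i\phi(f)}$. Fix a smooth function $k$ on $(0,T)$ that equals $1$ near $0$ and vanishes for $t\geq1$. Set $u(t,x)=k(t)g(x)$, and let $v=(1-\Delta)u$, computed on $0<t<T$. The Feynman--Kac and Cameron--Martin formulas give $\omega_{T,L}(W)=\int X_W\,d\nu_{T,L}$, where
\[
X_W=\exp\Big(i\phi(0,f)-\phi(v)-\tfrac12\int uv-\int\big(\wick{\cP(\phi+u)}-\wick{\cP(\phi)}\big)\Big).
\]
This functional does not depend on $L$, and depends only on the field in $[0,1]\times I$. It has all moments under $\nu_{T,L}$ by Nelson's estimate \cite[Chapter 8]{GJ}. For Weyl operators with disjoint supports, $X_{WW'}=X_WX_{W'}$. Spatial reflection followed by complex conjugation maps $X_W$ to $X_{W^\vartheta}$, where $W\mapsto W^\vartheta$ is conjugation by an antiunitary operator.

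By Kaplansky's density theorem it suffices to consider finite sums $B=\sum c_jW_j$. Their norm does not depend on the representation. Let $X=\sum c_jX_{W_j}$ and $a=|I|$. We now regard the spatial direction as time. The strip over $I$ with the insertion $X$ defines a Hilbert--Schmidt operator on $\cH_T$, which we write as $e^{-aE(T)}\hat X$. Then
\[
\omega_{T,L}(B)=\frac{\Tr(\hat Xe^{-(L-a)H_T})}{\Tr e^{-LH_T}} .
\]
Glue $2n$ alternately reflected copies of the strip into a torus, and read the result in the original direction. This gives
\[
\Tr(\hat X\hat X^*)^n=\omega_{T,2na}(B_1\cdots B_{2n})\,\Tr e^{-2naH_T},
\]
where each $B_i$ is a translate of $B$ or of $B^\vartheta$, and so has norm $\|B\|$. Letting $n\to\infty$ shows that $\|\hat X\|\leq\|B\|$. Consequently
\[
|\omega_{T,L}(B)-\avg{\Omega_T,\hat X\Omega_T}|\leq2\theta(\ell,T)\|B\|,
\]
and the same holds for $L'$. The claim follows from \eqref{eq:sbound}; it is trivial if $s(\ell,T)>1$.
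\end{proof}

\subsection{The infinite volume theory}

For $L'\in[L,2L]$ we have $\|\omega_{L,L'}-\omega_{L'}\|\leq2e^{-cL}$ by \eqref{eq:short}. We apply Lemma~\ref{lem:local} with $T=L$ and sum over dyadic scales. It follows that $\omega_L$ converges in norm on each $\cA(I)$ to a state $\omega$, and that
\begin{equation}\label{eq:vaclimit}
|\omega_L(B)-\omega(B)|\leq CLe^{-c(L-|I|)}\|B\|\qquad(B\in\cA(I),\ |I|<L).
\end{equation}
Let $(\cH,\Omega)$ be the GNS representation of $\omega$. From now on $L$ runs through powers of two, and we define
\begin{equation}\label{eq:m}
m=\liminf_{L\to\infty}\operatorname{gap}(H_L)>0.
\end{equation}
We will see in Section~\ref{ssec:finite} that this agrees with the definition in Theorem~\ref{thm:particles}.

\begin{proposition}\label{prop:limit}
The space $\cH$ carries a unitary representation of the Poincar\'e group which fixes $\Omega$ and maps local operators to local operators. The vacuum is unique, and $M\geq m$ on $\Omega^\perp$.
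\end{proposition}

\begin{proof}
The state $\omega$ is normal on each $\cA(I)$, and it is invariant under space and time translations by (F2). So $\cH$ is separable and the translations are unitarily implemented. For local $A$, the joint spectral measure of $(A-\omega(A))\Omega$ is the weak limit of its counterparts on circles. By (F1) and \eqref{eq:m}, it is supported in $\{E\geq\max(m,|p|)\}$. Thus the vacuum is unique and the representation is irreducible.

By the Reeh--Schlieder argument, $\Omega$ is cyclic and separating for the algebra of a half-line. Borchers' theorem \cite{Borchers} states that the modular group of this algebra has the commutation relations of the Lorentz boosts with the translations. The boosts so defined map translates of this wedge algebra to one another. Driessler \cite{Driessler} proved that Haag duality holds in locally normal irreducible representations of the algebra in (F2). Local algebras are therefore intersections of wedge algebras and their commutants, so the boosts preserve locality. Finally, the spectrum on $\Omega^\perp$ is boost invariant and lies in $\{E\geq m\}$, whence $M\geq m$.
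\end{proof}

The decomposition \eqref{eq:fibres} follows, and $m<\infty$ because $\cH\neq\C\Omega$. In terms of \eqref{eq:fibres}, for $\xi,\xi'\perp\Omega$,
\begin{equation}\label{eq:gram}
\int e^{ipx}\avg{\xi,U(x)\xi'}\,dx=\avg{\xi(p),\xi'(p)}_\fh,\qquad\Big(\int\proj{U(x)\xi}\,dx\Big)(p)=\proj{\xi(p)} .
\end{equation}

An operator $A$ on $\cH$ is \emph{almost local} if there are $A_r\in\cA((-r,r))$ with $\|A-A_r\|=O(r^{-\infty})$. This property is preserved by averaging over space-time translations with a Schwartz function. On the circle of length $L$ we use $A_{L/100}$ in place of $A$, and denote it again by $A$.

\begin{lemma}\label{lem:cluster}
Let $A^1,\dots,A^n$ be almost local. Let $W_L(t,x)$ and $W(t,x)$ be the truncated expectations of $\prod_j\alpha_{t_j}(A^j(x_j))$ in $\omega_L$ and in $\omega$, where $x_1=0$ and $|x_j|\leq L/2$. Then, for every $k$,
\[
|W_L|+|W|\leq C_k(1+|t|)^k(1+|x|)^{-k},\qquad|W_L-W|\leq C_k(1+|t|)^kL^{-k}.
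\]
\end{lemma}

\begin{proof}
The points can be split into two groups at distance at least $\max_j|x_j|/n$. If this distance is large compared with $1+|t|$, then by (F2), (F3) and almost locality all moments factorise between the groups, up to rapidly decaying errors. The truncated expectation is then of the size of these errors. Otherwise the first bound is trivial. The second bound follows from the first if $\max|x_j|\geq L/10$, and is trivial if $\max|t_j|\geq L/10$. In the remaining case all operators lie in the algebra of an interval of length $L/2$, up to $O(L^{-\infty})$, and we apply \eqref{eq:vaclimit}.
\end{proof}

\section{Counting states on the circle}

Let $N_L=\delta_0+n_L$ be the counting measure of the eigenvalues of $H_L$, so that $N_L(F)=\Tr F(H_L)$. By \eqref{eq:m}, $n_L$ is supported in $[m-o(1),\infty)$.

\subsection{From temperatures to energies}

Set $T_0=(2/c)\log L$, with $c$ as in \eqref{eq:sbound}. For large $L$ we then have $s(T,L')\leq1$ whenever $T\geq T_0$ and $L_0\le L'\leq2L$.

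\begin{lemma}\label{lem:filter}
Let $\kappa_L$ be complex measures on $[0,\infty)$. Suppose that, for some $c',C'>0$,
\[
\int e^{-T_0E}\,d|\kappa_L|\leq C',\qquad\Big|\int e^{-TE}\,d\kappa_L\Big|\leq C'e^{-c'\sqrt L}\quad\text{for }T\in[T_0,T_0+L^{1/4}].
\]
Then for all $E_1$ and $j$ there are $k$ and $C$, not depending on $\kappa_L$ otherwise, such that $|\kappa_L(F)|\leq CL^{-j}\|F\|_{C^k}$ for all $F\in C_c^\infty((0,E_1))$.
\end{lemma}

\begin{proof}
Let $G(y)=y^{-T_0}F(-\log y)$ on $[0,1]$. Then $\|G\|_{C^k}\leq C_kT_0^kL^{2E_1/c}\|F\|_{C^k}$. By Jackson's theorem there is a polynomial $Q$ of degree $n=\lfloor L^{1/4}\rfloor$ with $\|G-Q\|_\infty\leq C_kn^{-k}\|G\|_{C^k}$. A polynomial of degree $n$ that is bounded by $1$ on $[0,1]$ is bounded by $6^n$ on the unit circle, and hence so are its coefficients. We write
\[
F(E)=e^{-T_0E}Q(e^{-E})+e^{-T_0E}(G-Q)(e^{-E})
\]
and obtain
\[
|\kappa_L(F)|\leq C'(n+1)6^n\|Q\|_\infty e^{-c'\sqrt L}+C'\|G-Q\|_\infty .
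\]
It remains to take $k$ large.
\end{proof}

\subsection{The density of states}

\begin{proposition}\label{prop:count}
There is a locally finite positive measure $\varrho$ on $(0,2m)$, supported in $[m,2m)$, such that
\begin{align}
n_L(F)&=L\varrho(F)+O(L^{-\infty})&&\text{for }F\in C_c^\infty((0,2m)),\label{eq:count1}\\
n_L(F)&=\tfrac12L^2(\varrho*\varrho)(F)+O(L)&&\text{for }F\in C_c^\infty((0,3m)).\label{eq:count2}
\end{align}
\end{proposition}

\begin{proof}
The Laplace transform of $N_{2L}-N_L*N_L$ is $e^{s(T,2L)}-e^{2s(T,L)}$. By \eqref{eq:additive}, Lemma~\ref{lem:filter} applies and gives
\begin{equation}\label{eq:double}
n_{2L}(F)=2n_L(F)+(n_L*n_L)(F)+O(L^{-\infty})\qquad(F\in C_c^\infty((0,\infty))).
\end{equation}
If $F$ is supported in a fixed compact subset of $(0,2m)$, the convolution term vanishes for large $L$. We divide by $2L$ and sum over dyadic scales. This shows that $n_L(F)/L$ converges to a positive functional $\varrho(F)$, and that \eqref{eq:count1} holds with errors controlled by $C^k$ norms of $F$.

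Now let $\supp F\subset(0,3m)$. In $(n_L*n_L)(F)$ both energies are confined to a compact subset of $(0,2m)$. Applying \eqref{eq:count1} in each variable gives $(n_L*n_L)(F)=L^2(\varrho*\varrho)(F)+O(L^{-\infty})$. Thus $a_L=n_L(F)-\frac12L^2(\varrho*\varrho)(F)$ satisfies $a_{2L}=2a_L+O(L^{-\infty})$ by \eqref{eq:double}. Hence $a_L=O(L)$.
\end{proof}

\subsection{States of low energy are created locally}

Let $\ell$ be the power of two in $[\sqrt L,2\sqrt L)$. Split the circle of length $L$ into the arc $I=(0,L-\ell/2)$ and the complementary arc $J$.

\begin{proposition}\label{prop:created}
Let $0\leq F\in C_c^\infty((0,2m))$ with $\varrho(F)>0$, and let $\rho_L=F(H_L)/n_L(F)$. There are operators $A_j\in\cA(I)$, depending on $L$, such that $\sum_jA_j^*A_j\leq1$ and
\[
\Tr\Big|\rho_L-\sum_j\proj{A_j\Omega_L}\Big|\to0\qquad(L\to\infty).
\]
\end{proposition}

\begin{proof}
Let $B\in\cA(J)$ with $\|B\|\leq1$ and $\omega_L(B)=0$. For $R\in\{\ell,L\}$ define a measure $N_R^B$ by $N^B_R(G)=\Tr(G(H_R)B)$. Then $|N_R^B|\leq N_R$. The measure
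\[
\kappa_L=N_L^B*N_\ell-N_\ell^B*N_L
\]
has Laplace transform $e^{s(T,L)+s(T,\ell)}(\omega_{T,L}(B)-\omega_{T,\ell}(B))$. By Lemmas~\ref{lem:local} and~\ref{lem:filter}, $\kappa_L(F)=O(L^{-\infty})$ uniformly in $B$. Since $F$ is supported in $(0,2m)$, for large $L$ only the terms with exactly one nonzero energy contribute. So
\[
\kappa_L(F)=N_L^B(F)-N_\ell^B(F)-\omega_\ell(B)\,n_L(F).
\]
Here $|N_\ell^B(F)|\leq n_\ell(F)\leq C\ell$, and $\omega_\ell(B)=O(L^{-\infty})$ by \eqref{eq:vaclimit}. Hence $|\Tr(\rho_LB)|\leq C\ell/L$. In other words, the restrictions of $\rho_L$ and $\omega_L$ to $\cA(J)$ are at norm distance $\eta=O(L^{-1/2})$.

Let $\Psi\in\cH_L\otimes\ell^2(\mathbb N)$ be a purification of $\rho_L$. By Uhlmann's theorem for von Neumann algebras \cite{Alberti}, the supremum of $|\avg{\Psi,S(\Omega_L\otimes e_1)}|$ over contractions $S$ commuting with $\cA(J)\otimes1$ equals the square root of the transition probability of the two restricted states. This is at least $1-\eta/2$. We may therefore choose $S$ with $\|\Psi-S(\Omega_L\otimes e_1)\|^2\leq2\eta$. By (F2), the matrix entries $A_j=S_{j1}$ belong to $\cA(I)$. Taking the partial trace over the second factor completes the proof.
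\end{proof}

\subsection{Passing trace bounds to the line}

Let $Y_L$ on $\cH_L$ and $Y$ on $\Omega^\perp$ be bounded operators commuting with spatial translations. For local $A$, write $\xi_{A}=(A-\omega(A))\Omega$ and $\xi_{A,L}=(A-\omega_L(A))\Omega_L$. We say that $Y_L\to Y$ if, for all local $A$ and $A'$,
\[
\mathbf 1_{|x|\leq L/2}\avg{\xi_{A,L},U(x)Y_L\xi_{A',L}}\to\avg{\xi_A,U(x)Y\xi_{A'}}\quad\text{in }L^1(dx).
\]
By Lemma~\ref{lem:cluster}, we have $1\to1$, and $F(H_L)\to F(H)$ for $F\in C_c^\infty(\R)$.

\begin{lemma}\label{lem:fatou}
If $Y_L\geq0$ and $Y_L\to Y$, then
\[
\int\Tr_\fh Y(p)\,\frac{dp}{2\pi}\leq\liminf_{L\to\infty}\frac{\Tr Y_L}L .
\]
\end{lemma}

\begin{proof}
Choose local operators $A_1,A_2,\dots$ such that the vectors $\xi_{A_k}$ are total in $\Omega^\perp$. For $p\in(2\pi/L)\Z$, let $\Pi_p$ be the projection onto momentum $p$ in $\cH_L$. Define $S_L(p)\colon\C^n\to\cH_L$ by $e_k\mapsto\sqrt L\,\Pi_p\xi_{A_k,L}$, and $S(p)\colon\C^n\to\fh$ by $e_k\mapsto\xi_{A_k}(p)$. For $\epsilon>0$ we have $S_L(S_L^*S_L+\epsilon)^{-1}S_L^*\leq\Pi_p$, and therefore
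\[
\frac{\Tr Y_L}L\geq\frac1L\sum_{|p|\leq p_0}\tr\big[(S_L^*S_L+\epsilon)^{-1}S_L^*Y_LS_L\big](p).
\]
The matrices $S_L^*S_L$ and $S_L^*Y_LS_L$ are the Fourier transforms of the functions in the definition of $1\to1$ and $Y_L\to Y$. By \eqref{eq:gram}, they converge uniformly to the continuous matrices $S^*S$ and $S^*YS$. The Riemann sum thus converges to the corresponding integral. We now let $\epsilon\downarrow0$, $p_0\to\infty$ and $n\to\infty$, using monotone convergence. The claim follows because the $\xi_{A_k}(p)$ are total in $\fh$ for almost every $p$.
\end{proof}

\section{One-particle states}

\subsection{Finite multiplicity: proof of Theorem~\ref{thm:particles}}\label{ssec:finite}

Let $\sigma(F)=\int\Tr_\fh F(H(p))\,\frac{dp}{2\pi}$ be the density of states in infinite volume.

\begin{proof}[Proof of Theorem~\ref{thm:particles}]
Let $0\leq F\in C_c^\infty((0,2m))$. By Lemma~\ref{lem:fatou} and \eqref{eq:count1},
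\begin{equation}\label{eq:upper}
\sigma(F)\leq\varrho(F)<\infty .
\end{equation}
Take $F=1$ on $[m,2m-\epsilon/2]$. Then $F(H(p))\geq\mathbf 1_{[m,2m-\epsilon]}(M)$ for all small $p$, so this projection has finite rank on $\fh$.

It remains to show that $m\in\operatorname{spec}M$. Let $F\geq0$ be supported near $m$ with $F(m)>0$. By \eqref{eq:m}, $n_L(F)$ is bounded away from zero along a subsequence, so \eqref{eq:count1} forces $\varrho(F)>0$. Proposition~\ref{prop:equal} below uses only the finite rank property just proved, and gives $\sigma(F)>0$. Since $M\geq m$ and the support of $F$ can be arbitrarily small, $m\in\operatorname{spec}M$.
\end{proof}

\subsection{Creation operators}

\begin{lemma}\label{lem:creation}
Let $\zeta\in C_c^\infty((0,2m))$ with $0\leq\zeta\leq1$. There are finitely many almost local operators $C_i$, and eigenvalues $m_i<2m$ of $M$, with the following properties. The energy-momentum transfer of $C_i$ is a compact subset of $\{E>0\}$, so that $C_i^*\Omega=0$. The vectors $\xi_i=C_i\Omega$ satisfy $M\xi_i=m_i\xi_i$ and
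\begin{equation}\label{eq:frame}
\sum_i\proj{\xi_i(p)}=\zeta(H(p))^2 .
\end{equation}
\end{lemma}

\begin{proof}
Only finitely many eigenvalues of $M$ contribute to the right-hand side, and we treat them separately. Fix one of them, $m'$, with eigenspace $\fh'$. Let $K$ be a compact interval whose interior contains the support of $p\mapsto\zeta(\sqrt{p^2+m'^2})$.

The mass shell of $m'$ is isolated. Hence we can average a local operator over space-time translations to obtain an almost local operator $A'$ with compact energy-momentum transfer in $\{E>0\}$, such that $A'\Omega$ lies on this shell and its component over $K$ is that of the original vector. For a finite family $A'_k$ of such operators, the Gram matrix $\Gamma_{kl}(p)=\avg{(A_k'\Omega)(p),(A_l'\Omega)(p)}$ is smooth by \eqref{eq:gram} and Lemma~\ref{lem:cluster}. Its rank is at most $\dim\fh'$.

Local vectors are total, so some finite family attains this rank at some momentum. Applying a boost to the local operators, we find that the same is true at any prescribed momentum. By compactness, one finite family has rank $\dim\fh'$ throughout $K$. The inverse square root $\Gamma(p)^{-1/2}$, taken on the range of $\Gamma(p)$, is then smooth on $K$. Set $C_i=\sum_k\int u_{ki}(x)A_k'(x)\,dx$, where the Schwartz functions $u_{ki}$ are defined by
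\[
\int u_{ki}(x)e^{-ipx}dx=\zeta\big(\sqrt{p^2+m'^2}\big)\,(\Gamma(p)^{-1/2})_{ki}.
\]
Then $\sum_i\proj{\xi_i(p)}$ is $\zeta^2$ times the projection onto $\fh'$.
\end{proof}

\subsection{No states are lost in infinite volume}

\begin{proposition}\label{prop:equal}
We have $\sigma=\varrho$ on $(0,2m)$.
\end{proposition}

\begin{proof}
By \eqref{eq:upper}, it suffices to prove $\varrho(F)\leq\sigma(F)$ for $F$ as in Proposition~\ref{prop:created}. Let $\rho_L$, $A_j$, $I$ and $\ell$ be as in that proposition, and set $\rho_L'=\sum_j\proj{A_j\Omega_L}$. Apply Lemma~\ref{lem:creation} with $\zeta=1$ on $\supp F$, and define
\[
Q_L=\sum_i\int_{\R/L\Z}\proj{C_i(x)\Omega_L}\,dx .
\]
These operators are uniformly bounded, by Lemma~\ref{lem:cluster} and Schur's test. By \eqref{eq:gram} and \eqref{eq:frame}, their analogue on the line equals $\zeta(H)^2$. Since $A_j\in\cA(I)$, we may also let $A_j$ act on $\cH$. We compute
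\[
\Sigma=\sum_j\avg{A_j\Omega,\zeta(H)^2A_j\Omega}=\sum_i\int_\R\sum_j|\omega(C_i(x)^*A_j)|^2\,dx
\]
in two ways.

First, for $|t|\leq\ell/10$, the operator $\sum_jA_j^*\alpha_t(A_j)$ is a contraction in the algebra of an interval of length at most $L-\ell/4$. By \eqref{eq:vaclimit}, its expectations in $\omega$ and $\omega_L$ differ by $O(L^{-\infty})$. We integrate against the Fourier transform of $\zeta^2$, to which larger times contribute $O(L^{-\infty})$. This gives
\[
\Sigma=\Tr\big(\rho_L'\zeta(H_L)^2\big)+o(1)=\Tr\big(\rho_L\zeta(H_L)^2\big)+o(1)=1+o(1).
\]

Second, for every unit vector $\beta\in\ell^2(\mathbb N)$, the operator $\sum_j\beta_jA_j$ is a contraction in $\cA(I)$. Bounds on $\omega(C_i(x)^*A)$ that are uniform over such contractions $A$ therefore also bound the $\ell^2$ norm of the sequence $(\omega(C_i(x)^*A_j))_j$. If $\dist(x,I)>\ell/10$, this norm is $O(\dist(x,I)^{-\infty})$, by (F3) and $\omega(C_i)=0$. If $\dist(x,I)\leq\ell/10$, we approximate $C_i$ by an operator in $\cA((-\ell/20,\ell/20))$. Then \eqref{eq:vaclimit} allows us to replace $\omega$ by $\omega_L$, with an error $O(L^{-\infty})$. These points $x$ form an interval shorter than $L$, so
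\[
\Sigma\leq\Tr(\rho_L'Q_L)+o(1)=\Tr(\rho_LQ_L)+o(1)=\frac L{n_L(F)}\sum_i\avg{C_i\Omega_L,F(H_L)C_i\Omega_L}+o(1).
\]
By Lemma~\ref{lem:cluster} and \eqref{eq:frame}, the last sum converges to $\sigma(F\zeta^2)=\sigma(F)$. Together with \eqref{eq:count1}, this gives $1\leq\sigma(F)/\varrho(F)$.
\end{proof}

\section{Two-body asymptotic completeness}\label{sec:ac}

Fix $E_*\in(2m,3m)$ and $F\in C_c^\infty((0,E_*))$ with $0\leq F\leq1$. Apply Lemma~\ref{lem:creation} with $\zeta=1$ on $[m,E_*-m]$, which is possible because $E_*-m<2m$. Let $\cK$ be the space of square integrable functions $g_{ij}(x,y)$ on $\R^2$, and define $V\colon\cK\to\Omega^\perp$ by
\[
Vg=\frac1{\sqrt2}\sum_{i,j}\iint g_{ij}(x,y)\,C_i(x)C_j(y)\Omega\,dx\,dy,\qquad X=VV^* .
\]
The map $V$ is bounded, by Lemma~\ref{lem:cluster} and Schur's test. We define $V_L$ and $X_L$ on the circle by the same formulas.

\subsection{Pairs of particles exhaust the density of states}

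\begin{proposition}\label{prop:HS}
The operator $Y=(1-X)F(H)(1-X)$ satisfies $\int\Tr_\fh Y(p)\,dp<\infty$.
\end{proposition}

\begin{proof}
Let $Y_L=(1-X_L)F(H_L)(1-X_L)$. Then
\begin{equation}\label{eq:three}
\Tr Y_L=n_L(F)-2\Tr\big(V_L^*F(H_L)V_L\big)+\Tr\big(V_L^*F(H_L)V_L\,V_L^*V_L\big).
\end{equation}
Let $w_{i'i}(t,x)=\avg{\xi_{i'},e^{itH}U(x)\xi_i}$. The kernel of $V_L^*e^{itH_L}V_L$ is a four-point function, which we expand into truncated functions. Since $C_i^*\Omega=0$, Lemma~\ref{lem:cluster} shows that it equals
\begin{equation}\label{eq:kernel}
\tfrac12w_{i'i}(t,x-x')w_{j'j}(t,y-y')+\tfrac12w_{j'i}(t,x-y')w_{i'j}(t,y-x')+\tfrac12W_L
\end{equation}
up to $O((1+|t|)^kL^{-k})$ for every $k$. Here differences are taken in $[-L/2,L/2]$. The truncated four-point function $W_L$ decays rapidly in the diameter of $\{x,y,x',y'\}$, with constants growing polynomially in $t$.

We insert \eqref{eq:kernel} into the two traces in \eqref{eq:three} and integrate against $\hat F(t)$. Every term in which the decaying factors connect all spatial variables is $O(L)$. In the first trace this leaves only the first term of \eqref{eq:kernel}. In the second trace it leaves the product of the two first terms and the product of the two second terms, which are equal. By \eqref{eq:gram} and \eqref{eq:frame},
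\[
\tr w(t,0)=\int e^{itE}\zeta(E)^2\,d\sigma(E),\qquad\int\tr\big[w(t,x)w(0,-x)\big]\,dx=\int e^{itE}\zeta(E)^4\,d\sigma(E).
\]
The two traces therefore equal
\[
\frac{L^2}2\iint F(E+E')\,\zeta(E)^r\zeta(E')^r\,d\sigma(E)\,d\sigma(E')+O(L),
\]
with $r=2$ and $r=4$ respectively. If $E,E'\geq m$ and $E+E'\in\supp F$, then $\zeta(E)=\zeta(E')=1$. By Proposition~\ref{prop:equal}, both traces are thus $\frac12L^2(\varrho*\varrho)(F)+O(L)$. By \eqref{eq:count2}, so is $n_L(F)$. The terms of order $L^2$ in \eqref{eq:three} cancel, and $\Tr Y_L=O(L)$.

It remains to check that $Y_L\to Y$. For local $A$, the function $\avg{\xi_A,e^{itH}C_i(x)C_j(y)\Omega}$ is a truncated three-point function. Its analogue on the circle is one too, up to $O((1+|t|)^kL^{-k})$. Each term in $\avg{\xi_{A,L},U(x)Y_L\xi_{A',L}}$ is therefore an integral of a product of truncated functions that connect all spatial variables. Lemma~\ref{lem:cluster} and dominated convergence give $Y_L\to Y$, and Lemma~\ref{lem:fatou} applies.
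\end{proof}

\subsection{Propagation: proof of Theorem~\ref{thm:ac}}

For a bounded function $q\geq0$ on $\R$, we write $q(t)\rightsquigarrow0$ if $\frac1T\int_0^Tq(t)\,dt\to0$ as $T\to\infty$. This property is preserved under convolution with an integrable function.

Let $\varepsilon_i(p)=\sqrt{p^2+m_i^2}$. On $\cK$, let $H_0$ and $P_0$ be the Fourier multipliers $\varepsilon_i(p)+\varepsilon_j(p')$ and $p+p'$, where $p$ and $p'$ are dual to $x$ and $y$. Then $PV=VP_0$.

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
We treat the outgoing case; the incoming one follows by reversing the direction of time. The orthogonal complement of $\cH_1\oplus\cH_2^+$ in the range of $\mathbf 1_{[m,3m)}(M)$ is Poincar\'e invariant, and $M$ has no eigenvalue on it. Suppose that it is nonzero. Using a boost and spectral projections, we find in it a vector $\psi\neq0$ with $\operatorname{ess\,sup}_p\|\psi(p)\|<\infty$, whose energy-momentum support is a compact set $\Delta\subset\{E<3m\}$. We can also arrange that $\Delta$ avoids the countably many hyperbolas whose mass is a sum of two eigenvalues of $M$ below $2m$. Choose $E_*$ and $F$ such that $F(H)\psi=\psi$, and set
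\[
\psi_t=e^{-itH}\psi,\qquad g_t=V^*\psi_t .
\]

We will use the following form of the RAGE theorem. If $K$ acts fibrewise and $\int\|K(p)\|_{\mathrm{HS}}^2\,dp<\infty$, then
\begin{equation}\label{eq:rage}
\|K\psi_t\|\rightsquigarrow0 .
\end{equation}
Indeed, $\psi(p)$ has continuous spectral measure for $H(p)$, so Wiener's theorem applies in almost every fibre. We conclude by dominated convergence.

\smallskip
\noindent\emph{Step 1: $g_t$ carries the norm of $\psi$.} Let $K=F(H)^{1/2}(1-X)$. Then $\|\psi\|^2-\|g_t\|^2=\avg{\psi_t,K\psi_t}$. By Proposition~\ref{prop:HS} and \eqref{eq:rage},
\begin{equation}\label{eq:norm}
\big|\|\psi\|^2-\|g_t\|^2\big|\rightsquigarrow0 .
\end{equation}
We will reach a contradiction by proving that $\|g_t\|\rightsquigarrow0$.

\smallskip
\noindent\emph{Step 2: $g_t$ almost solves the free equation.} Let $k_i$ be a Schwartz function whose Fourier transform equals $\varepsilon_i$ near the momentum transfer of $C_i$. Set $\dot C_i=[H,C_i]-\int k_i(x)C_i(x)\,dx$. This operator is almost local, and $\dot C_i\Omega=\dot C_i^*\Omega=0$. Hence
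\[
(HV-VH_0)g=\frac1{\sqrt2}\sum_{i,j}\iint g_{ij}(x,y)\,U(x)\Phi_{ij}(y-x)\,dx\,dy,\qquad\Phi_{ij}(r)=[\dot C_i,C_j(r)]\Omega .
\]
We have $\Phi_{ij}(r)\perp\Omega$, and $\|\Phi_{ij}(r)\|$ decays rapidly in $r$ by almost locality. With $R=(HV-VH_0)^*$, it follows that
\begin{equation}\label{eq:evolution}
i\partial_tg_t=H_0g_t+R\psi_t .
\end{equation}
Write $r=x-y$. By \eqref{eq:gram}, the operator $(1+r^2)R$ acts fibrewise, and the integral of its squared Hilbert--Schmidt norm is a constant multiple of $\sum_{i,j}\int(1+r^2)^2\|\Phi_{ij}(r)\|^2dr<\infty$. So $q(t)=\|(1+r^2)R\psi_t\|$ is bounded, and $q(t)\rightsquigarrow0$ by \eqref{eq:rage}.

Suppose that $g$ has one nonzero component, which is a product of two wave packets with disjoint velocity supports. Then $e^{itH}Ve^{-itH_0}g$ is a Haag--Ruelle approximant, and it converges as $t\to\infty$ to a vector in $\cH_2^+$. Such functions $g$ are total in $\cK$, and $\psi\perp\cH_2^+$. Hence
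\begin{equation}\label{eq:weak}
e^{itH_0}g_t\to0\quad\text{weakly as }t\to\infty .
\end{equation}

\smallskip
\noindent\emph{Step 3: the two velocities are different.} Choose $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $\Delta$, with support disjoint from the hyperbolas of mass $m_i+m_j$. Then $g_t=V^*\chi(H,P)\psi_t$. By the Fourier transform in the energy variable and Duhamel's formula,
\[
\|g_t-\chi(H_0,P_0)g_t\|\leq C\int(1+|\tau|)^{-3}\int_{|u|\leq|\tau|}q(t+u)\,du\,d\tau\rightsquigarrow0 .
\]
If $\varepsilon_i'(p)=\varepsilon_j'(p')$, then the total mass is $m_i+m_j$. Therefore $\chi(H_0,P_0)=a_++a_-$, where $a_\pm$ are smooth compactly supported multipliers such that, for some $v>0$,
\[
\pm\big(\varepsilon_i'(p)-\varepsilon_j'(p')\big)\geq v\quad\text{on }\supp a_\pm .
\]

\smallskip
\noindent\emph{Step 4: incoming and outgoing parts.} We show that $\|a_+g_t\|\rightsquigarrow0$. The proof for $a_-$ is the same with $r$ replaced by $-r$. At fixed total momentum, $e^{iuH_0}a_+$ is a convolution in $r$. For $u\geq0$, integration by parts shows that its kernel is $O((1+u+|r|)^{-\infty})$ on $r\geq-vu/2$, uniformly in the total momentum. Similarly, the kernel of $e^{-iuH_0}a_+$ decays rapidly on $r\leq vu/2$. Splitting the initial position at $|r|=vu/4$, we obtain
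\begin{equation}\label{eq:enss}
\|\mathbf 1_{r>0}\,e^{iuH_0}a_+(1+r^2)^{-1}\|+\|\mathbf 1_{r<0}\,e^{-iuH_0}a_+(1+r^2)^{-1}\|\leq C(1+u)^{-2}\qquad(u\geq0).
\end{equation}
Integrating \eqref{eq:evolution} towards the future and using \eqref{eq:weak} gives
\[
\mathbf 1_{r>0}\,a_+g_t=i\int_0^\infty\mathbf 1_{r>0}\,e^{iuH_0}a_+R\psi_{t+u}\,du .
\]
Integrating it from time $0$ gives
\[
\mathbf 1_{r<0}\,a_+g_t=\mathbf 1_{r<0}\,e^{-itH_0}a_+g_0-i\int_0^t\mathbf 1_{r<0}\,e^{-iuH_0}a_+R\psi_{t-u}\,du .
\]
The first term on the right tends to zero, by \eqref{eq:enss} and a density argument. Consequently
\[
\|a_+g_t\|\leq o(1)+C\int_\R(1+|u|)^{-2}q(t+u)\,du\rightsquigarrow0 .
\]
Together with Step 3, this shows that $\|g_t\|\rightsquigarrow0$. By \eqref{eq:norm}, $\psi=0$, which is a contradiction.

The last assertions of the theorem follow because $M$ is absolutely continuous on $\cH_2^\pm$.
\end{proof}

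\section{Verification of the assumption}

\subsection{Stability and weak coupling}\label{ssec:open}

By Nelson's estimate, $Z(L,L)$ is continuous in the coefficients of a polynomial of fixed degree, uniformly for $L$ in compact sets. If \eqref{eq:G} holds for $\cP$, then $D\le1/512$ on some interval $[L_*,2L_*]$. So Proposition~\ref{prop:criterion} applies to all nearby polynomials, with the same constants. For the free field $D(L)\to0$, by the formula for $Z_0$. Since $Z\to Z_0$ for the interaction $\lambda\cP$ as $\lambda\downarrow0$, the same argument gives \eqref{eq:G} at weak coupling.

\subsection{The $\phi^4_2$ model: proof of Theorem~\ref{thm:phi4}}

Fix $\lambda$ and $\mu$, and write $Z(L;h)$ and $D(L;h)$ for the quantities on square tori. By symmetry we may take $h\geq0$. We first use Spencer's observation \cite{Spencer} that a large field is equivalent to weak coupling. We then continue analytically in $h$, in the spirit of \cite{PL,GRS}.

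\begin{lemma}\label{lem:large}
There is a nondegenerate interval $\mathcal J\subset(0,\infty)$ such that $D(L;h)\leq Ce^{-cL}$ for all $h\in\mathcal J$ and all large $L$.
\end{lemma}

\begin{proof}
For large $\kappa$, set $\mu_\kappa=\mu-\frac{3\lambda}{2\pi}\log\kappa$, and define $\phi_0>0$ and $h>0$ by
\[
\kappa^2=\mu_\kappa+3\lambda\phi_0^2,\qquad h=\mu_\kappa\phi_0+\lambda\phi_0^3 .
\]
We shift the field by $\phi_0$, Wick order with respect to the mass $\kappa$, and rescale lengths by $\kappa$. This changes $\log Z$ only by a multiple of the area. Hence $D(L;h)$ equals $D(\kappa L)$ for the polynomial
\[
W(\phi)=a\phi^4+b\phi^3,\qquad a=\frac\lambda{4\kappa^2},\qquad b=\frac{\lambda\phi_0}{\kappa^2}.
\]
As $\kappa\to\infty$, we have $a,b\to0$ and $b^2/(4a)\to1/3$. Thus $\tilde W=W+\frac25\phi^2\geq c(a\phi^4+\phi^2)$ for large $\kappa$. The Wick ordering of $\tilde W$ with respect to a variance $\gamma\geq1$ is then bounded below by $-C\gamma^2$, uniformly in $\kappa$. By Nelson's estimate, $\exp(-\int\wick{\tilde W})$ is bounded in every $L^p(\nu^\GFF)$, uniformly in $\kappa$ and in torus sizes from a compact set. Moreover, $\exp(\frac25\int\wick{\phi^2})\in L^{6/5}(\nu^\GFF)$, since $\frac25\cdot\frac65<\frac12$. So $\exp(-\int\wick W)$ is uniformly integrable, and it converges to $1$ in probability. The partition function of $W$ therefore converges to $Z_0$, and we conclude as in Section~\ref{ssec:open}.
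\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phi4}]
Let $h_1$ be large, with $\mathcal J\subset(0,h_1)$. For real $|h|\leq4h_1$ and $L\geq1$, we have $|\log Z(L;h)|\leq CL^2$. The lower bound is Jensen's inequality, and the upper bound follows from $D\geq0$ by reduction to $L\in[1,2]$.

By the Lee--Yang theorem \cite{SG}, $\log Z(L;h)$ is analytic in $\re h>0$. Its real part is at most $\log Z(L;\re h)$. The Borel--Carath\'eodory inequality on a half-disc then gives, for small $\eta>0$,
\[
|D(L;h)|\leq CL^2/\eta\qquad\text{on }\mathcal D_\eta=\{\re h>\eta,\ |h|<2h_1\}.
\]
Seen from a real point $h\in[2\eta,h_1]$, the harmonic measure of $\mathcal J$ in $\mathcal D_\eta\setminus\mathcal J$ is at least $c\eta$. The two-constants theorem and Lemma~\ref{lem:large} yield
\begin{equation}\label{eq:twoconst}
D(L;h)\leq CL^2\eta^{-1}e^{-c\eta L}\qquad(2\eta\leq h\leq h_1),
\end{equation}
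with constants independent of $\eta$. Since $h_1$ is arbitrary, this proves \eqref{eq:G} for every $h>0$.

Now suppose that $\sup_L\chi_L<\infty$. The Lee--Yang property gives a product formula $Z(L;h)/Z(L;0)=e^{\beta h^2}\prod_j(1+h^2/y_j^2)$, with $\beta\geq0$ and real $y_j$ \cite{Newman}. Since $0\leq u-\log(1+u)\leq u^2/2$ for $u\geq0$, it follows that
\[
\Big|\log\frac{Z(L;h)}{Z(L;0)}-\frac12L^2\chi_Lh^2\Big|\leq\frac{|u_4|}{24}h^4,
\]
where $u_4$ is the fourth cumulant of $\int\phi$ at $h=0$. The first skeleton inequality \cite{BFS} gives $|u_4|\leq C\lambda L^2\chi_L^4$. Hence $D(L;h)=D(L;0)+a_Lh^2+O(L^2h^4)$ for some number $a_L$ that does not depend on $h$. Eliminating $a_L$, we obtain
\[
3D(L;0)=4D(L;h)-D(L;2h)+O(L^2h^4).
\]
We take $h=L^{-3/4}$. The error term is $O(1/L)$, and the other two terms on the right tend to zero by \eqref{eq:twoconst} with $\eta=h/2$. This proves \eqref{eq:G} for $h=0$.
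\end{proof}

\end{document}
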